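\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\ii}{\mathrm i}

\begin{document}
\title{Entity Ranking Is Equivalent to Gaussian Regression}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies ranking under the Bradley--Terry--Luce (BTL) model, with or without covariates. We show that the whole statistical experiment is equivalent to a Gaussian linear model with the same Fisher information, up to an arbitrarily small relative change in the noise level. The comparisons can be turned into an estimator of all $n$ scores whose joint law is close in total variation to a normal law centered at the truth, with a known and nearly efficient covariance. Conversely, the comparisons can be generated from a slightly more precise Gaussian observation. One comparison per pair is enough. For bounded scores, the equivalence holds on Erd\H{o}s--R\'enyi graphs as soon as $np/\log n\to\infty$. It also holds for every comparison graph, and every logistic regression design, with $N$ observations, bounded linear predictors and leverages $o(1/\log^2N)$. One logarithmic factor is necessary. For covariate assisted ranking with sparse intrinsic scores, we deduce the minimax rate for the covariate effects, the sharp detection boundary for the goodness-of-fit test, and simultaneous confidence intervals for ranks.
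\end{abstract}

\section{Introduction}

Rankings of athletes, journals, products and language models are routinely built from pairwise comparisons. The standard description of such data is the BTL model \cite{BT,Luce}, in which item $i\in[n]$ has a latent score $\theta_i$ and
\[
\PP(\text{item $i$ is preferred over item $j$})=\frac{e^{\theta_i}}{e^{\theta_i}+e^{\theta_j}} .
\]
When the items carry covariates $x_i\in\R^d$, Fan, Hou and Yu \cite{FHY} write
\begin{equation}\label{eq:sparse}
\theta_i=\alpha_i+x_i^\top\beta ,
\end{equation}
where at most $k$ of the intrinsic scores $\alpha_i$ are nonzero. They observe $L$ comparisons on each edge of an Erd\H{o}s--R\'enyi graph with edge probability $p$. They construct a debiased penalized estimator, a test of $\alpha=0$, and confidence intervals for ranks. Their work leaves the limits of these tasks open. How many exceptional items can be tolerated in inference on $\beta$? Which departures from $\alpha=0$ can be detected? How sparse can the graph be?

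Such questions are much better understood in the mean-shift regression model \cite{SO}
\begin{equation}\label{eq:shift}
Y_i=\alpha_i+x_i^\top\beta+\sigma Z_i,\qquad Z_i\sim\cN(0,1)\text{ independent}.
\end{equation}
The ranking literature has established Gaussian behavior one estimator and one statistic at a time. Behind these results lies a more basic question: do the comparisons contain the same information as a Gaussian observation of the scores? A positive answer would transfer all Gaussian procedures and all Gaussian lower bounds at once.

Classical theory does not suggest a positive answer. Known Gaussian approximations of discrete experiments with $n$ free parameters need more than $n^2$ observations \cite{Carter,RSH}. In ranking there may be only slightly more than $n\log n$. Moreover, each observation is a single bit that depends on two unknown scores, so the experiment does not split into one-dimensional problems.

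We show that the answer is nevertheless positive once an arbitrarily small fraction $\eta$ of the information is given up. If $\cI(\theta)$ is the Fisher information, the comparisons are more informative than a Gaussian observation with precision $(1-\eta)\cI(\theta)$ and less informative than one with precision $(1+\eta)\cI(\theta)$. Both statements hold up to a small error in total variation.

The proof rests on an exact representation of the logistic normalizing constant on an interval,
\[
1+e^t=\int e^{mt+st^2/2}\,\mu(dm,ds),
\]
with a positive measure $\mu$. It lets one comparison act as a Gaussian observation with a random precision $s$. This precision is sometimes negative, but its mean can be made close to the Fisher information, and the negative values disappear in a sum over many comparisons. To carry out the exchange we need a preliminary estimator that is already Gaussian. We obtain it by starting from pure noise and showing that repeated exchanges forget the starting point.

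To summarize, the contributions are as follows. We prove the equivalence for arbitrary comparison graphs and logistic designs under a condition on leverage alone. For the random graphs used in \cite{FHY}, we prove it down to the connectivity threshold, up to a factor that may diverge arbitrarily slowly. We then answer the three questions above. In particular, $\beta$ can be estimated at the parametric rate if and only if $k=O(\sqrt n)$.

\subsection{Related Works}

Asymptotic normality of individual BTL scores goes back to Simons and Yao \cite{SY}. On Erd\H{o}s--R\'enyi graphs, optimal entrywise rates were obtained in \cite{CFMW}, sharp constants for top-$K$ and full ranking in \cite{CGZ1,CGZ2}, and distributional expansions in \cite{GSZ}. Entrywise guarantees on general graphs appear in \cite{Chen,HLX,YM}. Item covariates are treated in \cite{FHY0,FHY}, and covariates that vary between comparisons in \cite{DHJX,Yan,LLHX}. These papers concern particular estimators or loss functions. To our knowledge, none of them compares the experiments themselves.

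The comparison of experiments in total variation is due to Le Cam \cite{LC86}, who also studied the value of additional observations \cite{LC74}. Asymptotic equivalence to Gaussian models is known for regression, density estimation and nonparametric generalized linear models \cite{BL,Nus,GN}. Those results allow no change in the noise level, and they rely on smoothness of the parameter. Comparisons that become possible in large samples, or with the help of an auxiliary experiment, are studied for two-point parameter spaces in \cite{MPST}. Reductions that convert one observation at a time are developed in \cite{BBH,LBP}.

Our representation extends the P\'olya--Gamma identity for $1/(1+e^t)$ used in \cite{PSW}. We need the function $1+e^t$ as well, and we need the mean precision to match the Fisher information at any prescribed point. We also use Lindeberg's replacement method. On the Gaussian side, our applications use the detection boundary of \cite{Ing,DJ,ACP} and adapt to regression the Fourier estimator and the rate found for a location parameter by Kotekal and Gao \cite{KG}.

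\subsection{Roadmap}

Section \ref{sec:main} formulates the problem and states the equivalence for general designs. Section \ref{sec:er} treats Erd\H{o}s--R\'enyi graphs. Section \ref{sec:app} gives the applications to model \eqref{eq:sparse}. The proofs are in the appendices.

\subsection{Notation}

We write $\phi(t)=e^t/(1+e^t)$, and $g_v$ for the density of $\cN(0,v)$. The order $\preceq$ is the positive semidefinite order, $\Id$ is the identity matrix, and $e_i$ is a coordinate vector. Total variation distance and relative entropy are denoted by $\TV$ and $\KL$. We say that a variable can be \emph{generated} from another, with error $\delta$, if a randomized map that does not depend on the unknown parameter produces its law up to $\delta$ in total variation. Positive constants $c,C$ may change from line to line. They depend only on quantities that are declared fixed.

\section{Problem Setup and Equivalence Results}\label{sec:main}

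Let $b_1,\dots,b_N$ span $\R^q$. We observe independent binary variables with
\begin{equation}\label{eq:model}
\PP(y_e=1)=\phi(t_e),\qquad t_e=b_e^\top\theta,\qquad e\in[N].
\end{equation}
For the BTL model on a connected graph, we center the scores, identify $\mathbf 1^\perp$ with $\R^{n-1}$, and take $b_e=e_i-e_j$ for a comparison of $i$ with $j$. Covariates that vary between comparisons are included by appending them to $b_e$. We refer to $y=(y_e)$ as the comparisons in all cases.

For $w\in\R^N$ put $G(w)=\sum_ew_eb_eb_e^\top$, and define
\[
G=\sum_eb_eb_e^\top,\qquad h=\max_eb_e^\top G^{-1}b_e,\qquad \cI(\theta)=\sum_e\phi'(t_e)b_eb_e^\top .
\]
Thus $h$ is the largest leverage. In the BTL model it is the largest effective resistance between two items that are compared. We fix $B>0$ and work on
\[
\Theta_B=\{\theta:\max_e|b_e^\top\theta|\le B\}.
\]
With $w_B=\phi'(B)$, we have $w_BG\preceq\cI(\theta)\preceq G/4$ on this set.

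A \emph{Gaussian observation with precision $\Lambda$} is a vector $Y\sim\cN(\theta,\Lambda^{-1})$, or equivalently $\Lambda Y\sim\cN(\Lambda\theta,\Lambda)$. The second form also covers singular $\Lambda$. By sufficiency, such an observation can be split into independent ones with precisions $\Lambda_1$ and $\Lambda_2$ whenever $\Lambda_1+\Lambda_2\preceq\Lambda$.

Our first theorem turns the comparisons into a Gaussian observation.

\begin{theorem}\label{thm:up}
Fix $B>0$ and $\eta\in(0,1)$. For every design there is a randomized statistic $(\widehat\theta,\widehat\Lambda)$ such that, for every $\theta\in\Theta_B$,
\[
\TV\Big((\widehat\theta,\widehat\Lambda),\ (\theta+\Lambda^{-1/2}Z,\Lambda)\Big)\le CN^3e^{-c/\sqrt h}.
\]
Here $Z\sim\cN(0,\Id)$, and $\Lambda$ is a random matrix, independent of $Z$, with
$(1-\eta)\cI(\theta)\preceq\Lambda\preceq\cI(\theta)$.
\end{theorem}

The second theorem is the converse.

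\begin{theorem}\label{thm:down}
Fix $B>0$ and $\eta\in(0,1)$. For every design and every $\Lambda\succ0$, the comparisons can be generated from a Gaussian observation with precision $\Lambda$. The error is at most $CN^2e^{-c/h}$ at every $\theta\in\Theta_B$ for which $\Lambda\succeq(1+\eta)\cI(\theta)$.
\end{theorem}

The proofs are given in \S\ref{sec:pfmain}. The constants depend only on $B$ and $\eta$. If $h\log^2N\to0$, both errors are smaller than any power of $1/N$. No spectral gap, degree balance or repeated comparison is required. In the BTL model, only the score differences of compared items need to be bounded.

Composing a decision rule with either randomization gives the following consequence.

\begin{corollary}\label{cor:risk}
Let $\Theta\subseteq\Theta_B$, and suppose that $\Lambda_-\preceq(1-\eta)\cI(\theta)$ and $\Lambda_+\succeq(1+\eta)\cI(\theta)$ for all $\theta\in\Theta$. Consider any decision problem on $\Theta$ with loss in $[0,1]$. Let $\mathcal R$ be its minimax risk under \eqref{eq:model}, and let $\mathcal R(\Lambda)$ be its minimax risk given a Gaussian observation with precision $\Lambda$. Then
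\[
\mathcal R(\Lambda_+)-CN^2e^{-c/h}\ \le\ \mathcal R\ \le\ \mathcal R(\Lambda_-)+CN^3e^{-c/\sqrt h}.
\]
The same holds for Bayes risks under any prior on $\Theta$.
\end{corollary}

On all of $\Theta_B$ we may take $\Lambda_\pm$ to be constant multiples of $G$, which identifies minimax rates. For sharp constants, note that $|(\log\phi')'|\le1$, so
\begin{equation}\label{eq:stable}
\max_e|b_e^\top(\theta-\theta')|\le r\quad\Longrightarrow\quad e^{-r}\cI(\theta')\preceq\cI(\theta)\preceq e^r\cI(\theta').
\end{equation}
On such a neighborhood of $\theta'$ we may take $\Lambda_\pm=(1\pm\eta)e^{\pm r}\cI(\theta')$. The radius $r$ need not shrink with $N$.

The two theorems also compare different comparison graphs. Suppose that two designs have leverages $o(1/\log^2N)$ and that $\cI_2(\theta)\preceq(1-\eta)\cI_1(\theta)$. Then the outcomes on the second graph can be generated from those on the first, even if the graphs share no edge. To see this, apply Theorem \ref{thm:up} with $\eta/3$, and then Theorem \ref{thm:down} with $\Lambda=\widehat\Lambda$ and $\eta/2$.

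One logarithm in the leverage condition cannot be removed.

\begin{proposition}\label{prop:nec}
Fix $B,\kappa>0$. Compare each of $n-1$ items $L$ times with item $n$, so that $h=1/L$. There is $c>0$ such that, if $L\le c\log n$, any attempt to generate $\cN(\theta,(\kappa G)^{-1})$ has error at least $1/2-o(1)$ at some $\theta\in\Theta_B$.
\end{proposition}

The proof is in \S\ref{sec:pfnec}.

\section{Equivalence on Erd\H{o}s--R\'enyi Graphs}\label{sec:er}

We now let each pair be an edge independently with probability $p$, with $L\ge1$ comparisons per edge. The graph is part of the data. The expected Fisher information is
\[
\bar\cI(\theta)=pL\sum_{i<j}\phi'(\theta_i-\theta_j)(e_i-e_j)(e_i-e_j)^\top .
\]
Here $h\asymp1/(npL)$, so Theorem \ref{thm:up} applies when $npL\gg\log^2n$. The randomness of the graph lets us remove the extra logarithm.

\begin{theorem}\label{thm:er}
Fix $B>0$ and $\eta\in(0,1)$, and suppose that $np/\log n\to\infty$. Theorems \ref{thm:up} and \ref{thm:down} hold with $\bar\cI(\theta)$ in place of $\cI(\theta)$ and with error $o(1)$. The error is uniform over $L\ge1$ and over centered $\theta$ with $\max_i\theta_i-\min_i\theta_i\le B$.
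\end{theorem}

The proof is deferred to \S\ref{sec:pfer}. The graph is disconnected with high probability when $np\le(1-\epsilon)\log n$, so the condition is optimal up to a diverging factor. On $\mathbf 1^\perp$ we have $w_BnpL\,\Id\preceq\bar\cI(\theta)\preceq(npL/4)\Id$, which gives the link with \eqref{eq:shift}.

\begin{corollary}\label{cor:shift}
Under the conditions of Theorem \ref{thm:er}, put
\[
\sigma_-^2=\frac{4(1-\eta)}{npL},\qquad \sigma_+^2=\frac{1+\eta}{w_B\,npL}.
\]
For scores with any mean $\bar\theta$, the comparisons can be generated from $\cN(\theta,\sigma_-^2\Id)$, and $\cN(\theta-\bar\theta\mathbf 1,\sigma_+^2\Id)$ can be generated from the comparisons. Both errors are $o(1)$.
\end{corollary}

\section{Applications}\label{sec:app}

We return to model \eqref{eq:sparse}. Sections \ref{sec:beta} and \ref{sec:gof} use the Erd\H{o}s--R\'enyi design under the following assumption.

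\begin{assumption}\label{as}
The dimension $d\ge1$ and a constant $K$ are fixed, and $np/\log n\to\infty$. With $\bar x_i=(1,x_i^\top)^\top$, we have $\|\bar x_i\|_2\le K$ and $n^{-1}\sum_i\bar x_i\bar x_i^\top\succeq\Id/K$.
\end{assumption}

\subsection{Inference on Covariate Effects}\label{sec:beta}

Let $\Theta(k)=\{(\alpha,\beta):\|\alpha\|_0\le k,\ \|\alpha\|_\infty\le1,\ \|\beta\|_2\le1\}$ and
\[
r_{n,k}=\frac1{\sqrt{n^2pL}}\cdot\frac{1+k/\sqrt n}{\sqrt{\log(e+k^2/n)}} .
\]

\begin{theorem}\label{thm:beta}
Suppose that Assumption \ref{as} holds and $k\le n/\log n$. For every $a\in(0,1)$ there are an estimator $\widehat\beta$ and constants $c,C$ such that, for large $n$,
\[
\sup_{\Theta(k)}\PP\big(\|\widehat\beta-\beta\|_2>Cr_{n,k}\big)\le a,
\qquad
\inf_{\widetilde\beta}\sup_{\Theta(k)}\PP\big(\|\widetilde\beta-\beta\|_2>cr_{n,k}\big)\ge\frac14 .
\]
\end{theorem}

The proof is in \S\ref{sec:pfbeta}. The theorem also shows that $r_{n,k}$ is the optimal order for the radius of a confidence ball with uniform coverage above $3/4$. The parametric rate is attainable exactly when $k=O(\sqrt n)$. By comparison, the normal approximation for $\beta$ in \cite{FHY} requires $k^2\log n=o(np)$, which allows only a polylogarithmic $k$ near the connectivity threshold.

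\subsection{Goodness-of-Fit Test}\label{sec:gof}

Let $\cI_i(\beta)=pL\sum_{j}\phi'((x_i-x_j)^\top\beta)$ be the information on item $i$. Fix $a\in(1/2,1)$ and $\varrho>0$. We test $H_0:\alpha=0$ against
\[
H_1:\ \text{$\alpha$ has exactly $k=\lfloor n^{1-a}\rfloor$ nonzero entries, each with }\alpha_i^2\,\cI_i(\beta)=2\varrho\log n .
\]
Under both hypotheses, $\beta$ is unknown and $\|\beta\|_2\le1$. Define
\[
\varrho^*(a)=\begin{cases}a-1/2,&a\le3/4,\\(1-\sqrt{1-a})^2,&a>3/4.\end{cases}
\]

\begin{theorem}\label{thm:gof}
Suppose that Assumption \ref{as} holds. If $\varrho>\varrho^*(a)$, there is a test whose worst-case type I and type II errors tend to zero. If $\varrho<\varrho^*(a)$, the sum of these errors is at least $1-o(1)$ for every test.
\end{theorem}

The proof is in \S\ref{sec:pfgof}. The test in \cite{FHY} uses the largest standardized score. In the Gaussian model, such a statistic reaches the boundary only for $a\ge3/4$ \cite{DJ}.

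\subsection{Ranking Inferences}

Let the graph be arbitrary, and take $(\widehat\theta,\widehat\Lambda)$ from Theorem \ref{thm:up}. Denote the error in that theorem by $\delta$. Let $\widehat\sigma_{ij}$ be the standard deviation of $(e_i-e_j)^\top\widehat\Lambda^{-1/2}Z$. For any fixed collection of pairs, let $\widehat c$ be the $(1-a)$-quantile of
\[
\max_{(i,j)}|(e_i-e_j)^\top\widehat\Lambda^{-1/2}Z|/\widehat\sigma_{ij}
\]
given $\widehat\Lambda$. The intervals $\widehat\theta_i-\widehat\theta_j\pm\widehat c\,\widehat\sigma_{ij}$ then have simultaneous coverage within $\delta$ of $1-a$. Counting the intervals that lie on either side of zero gives simultaneous confidence intervals for ranks, as in \cite{FHY}.

Similarly, let $X$ be the centered covariate matrix, of any rank $d\le n-2$. Under $\alpha=0$, the statistic $\min_\beta(\widehat\theta-X\beta)^\top\widehat\Lambda(\widehat\theta-X\beta)$ is within $\delta$ of $\chi^2_{n-1-d}$ in total variation. On Erd\H{o}s--R\'enyi graphs both statements hold with $\delta=o(1)$ when $np\gg\log n$. The bootstrap bounds in \cite{FHY} require $np\gg\log^5n$.

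\section{Conclusion}

We have shown that pairwise comparisons are equivalent to a Gaussian linear model with the same information, up to a factor $1\pm\eta$, in the sparse regimes that are typical of ranking. Questions about the statistical limits of ranking can therefore be studied in the Gaussian model, as we illustrated for sparse intrinsic scores.

Three questions remain open. First, for general designs there is a gap between the sufficient condition $h=o(1/\log^2N)$ and the necessary condition $h=O(1/\log n)$. Second, our randomizations sample from explicit conditional laws, but we have not shown that this can be done in polynomial time. Third, it would be useful to treat other link functions and multiway comparisons.

\appendix

\section{Proof Outline and Basic Results}

The proof has three ingredients. Section \ref{sec:rep} represents $(1+e^t)^{\pm1}$ as a mixture of Gaussian exponentials. Section \ref{sec:lem} shows that such mixtures can be exchanged inside a long sum, and records a sufficiency property. These ingredients give Theorem \ref{thm:down} directly. They give Theorem \ref{thm:up} once a preliminary Gaussian observation has been constructed, which is done in \S\ref{sec:round} and \S\ref{sec:pfup}. All bounds in terms of $h$ are trivial unless $h$ is smaller than a constant, so we assume that it is.

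\subsection{Gaussian Representations}\label{sec:rep}

Call a positive multiple of $t\mapsto e^{mt+st^2/2}$ an \emph{atom}, and call $s$ its \emph{curvature}. For example, $g_v(t-x)$ is an atom of curvature $-1/v$. A positive measure $\mu$ on $\R^2$ \emph{represents} a positive analytic function $f$ on a compact interval $J$ if, for some $c>0$ and all $t$ in a neighborhood of $J$,
\begin{equation}\label{eq:rep}
f(t)=\int e^{mt+st^2/2}\,\mu(dm,ds),\qquad \int e^{c|s|}e^{mt+st^2/2}\,\mu(dm,ds)\le1/c .
\end{equation}
Let $\mu_t$ be the probability measure $e^{mt+st^2/2}\mu/f(t)$, and write $\E_t$ for its expectation. Put $u=m+st$ and $\bar s(t)=\E_ts$.

For $z=t+\ii\xi$ we have $|e^{mz+sz^2/2}|=e^{mt+st^2/2-s\xi^2/2}$. Hence the first integral in \eqref{eq:rep} is analytic on a complex neighborhood of $J$. Therefore
\begin{equation}\label{eq:cf}
\E_t\,e^{\ii u\xi-s\xi^2/2}=\frac{f(t+\ii\xi)}{f(t)}\qquad\text{for all $t\in J$ and $|\xi|\le c'$},
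\end{equation}
with some $c'>0$. The same argument shows that $\bar s$ is continuous. Using the second part of \eqref{eq:rep} at $t\pm\epsilon$ shows that $\E_te^{\pm\epsilon u}$ is bounded on $J$ for small $\epsilon$. Sums and products of representable functions are representable, by adding or convolving the measures. Under products, the mean curvatures $\bar s$ add.

\begin{lemma}\label{lem:entire}
Let $F$ be entire and real on $\R$, with $|F(z)|\le Ce^{C|z|^2}$. If $F>0$ on $J$, then $F$ is representable on $J$.
\end{lemma}

\begin{proof}
Choose $x_-<x_+$ such that $J\subset(x_-,x_+)$ and $F>0$ on $[x_-,x_+]$. For small $v>0$, let $F_v(x)=\E F(x+\ii\sqrt vZ)$, where $Z$ is standard normal. This function is real. It satisfies the same type of growth bound as $F$, uniformly in small $v$, and tends to $F$ locally uniformly as $v\to0$. By the mean value property,
\[
\int F_v(x)g_v(t-x)\,dx=\E F\big(t+\sqrt v(Z'+\ii Z)\big)=F(t),
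\]
where $Z'$ is an independent copy of $Z$.

Take $t<x_+<x$. A Brownian path from $x$ to $t$ must hit $x_+$, so
\[
g_v(t-x)=\int_0^v\frac{x-x_+}{\sqrt{2\pi\tau^3}}\,e^{-(x-x_+)^2/(2\tau)}\,g_{v-\tau}(t-x_+)\,d\tau .
\]
The analogous identity holds at $x_-$. Substituting, we obtain for $t\in(x_-,x_+)$
\[
F(t)=\int_{x_-}^{x_+}F_v(x)g_v(t-x)\,dx+\sum_\pm\int_0^vk_\pm(\tau)\,g_{v-\tau}(t-x_\pm)\,d\tau ,
\]
where
\[
k_\pm(\tau)=(2\pi\tau)^{-1/2}\int_0^\infty F_v(x_\pm\pm\sqrt\tau\,r)\,re^{-r^2/2}\,dr .
\]
As $v\to0$, the last integral tends to $F(x_\pm)>0$ uniformly in $\tau\le v$. Hence, for small $v$, all weights are positive and $k_\pm(\tau)\le C\tau^{-1/2}$. For $t$ near $J$, the distance to $x_\pm$ is bounded below, so $g_{v-\tau}(t-x_\pm)\le Ce^{-c/(v-\tau)}$. This gives the exponential moment in \eqref{eq:rep}.
\end{proof}

The next lemma controls the mean curvature at a chosen point.

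\begin{lemma}\label{lem:curv}
Let $f(t)=(1+e^t)^{\pm1}$, let $a\in J$, and let $w<\min_J(\log f)''$. Then $f$ has a representation on $J$ with $\bar s(a)>w$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the linear space of functions $F(t)/(1+e^t)$, where $F$ is entire, real on $\R$, and obeys the growth bound of Lemma \ref{lem:entire}. Let $\omega$ be the exit time of Brownian motion from $(-1/2,1/2)$. It has an exponential moment, and
\[
\frac1{1+e^t}=\frac12\,\E e^{-t/2-\omega t^2/2}.
\]
Together with Lemma \ref{lem:entire}, this shows that every member of $\mathcal F$ that is positive on $J$ is representable on $J$.

Choose $w<w_0<\min_J(\log f)''$. Let $f_0$ be the atom of curvature $w_0$ that agrees with $f$ to first order at $a$. In the variable $x=t-a$,
\[
f/f_0=1+x^2\rho(x),
\]
where $\rho$ belongs to $\mathcal F$ and is positive on $J$. It suffices to show that, for each $\gamma\in(0,\rho(0))$, the function $1+x^2\rho$ has a representation with mean curvature at least $-3\gamma$ at $x=0$.

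We first remove most of $\rho(0)$ using atoms on many scales. Choose $A>1$ with $2\rho(0)/(A^2-1)\le\gamma$. The function $\chi(v)=\cosh(Av)e^{-v^2/2}-1$ is even and bounded, and
\[
\chi(v)\le(A^2-1)v^2/2+C_A\min(v^4,1).
\]
For $0<\ell_0<\ell_1$ put $\lambda=\log(\ell_1/\ell_0)$ and
\[
Q(x)=\delta\int_{\ell_0}^{\ell_1}\ell\,\chi(x/\ell)\,d\ell,\qquad \delta=\frac{2(\rho(0)-\gamma)}{(A^2-1)\lambda}.
\]
Then $Q(x)/x^2$ belongs to $\mathcal F$ and equals $\rho(0)-\gamma$ at $x=0$. Since $\int_0^\infty\ell\min(x^4/\ell^4,1)\,d\ell=x^2$, we have
\[
Q(x)/x^2\le\rho(0)-\gamma+\delta C_A,\qquad Q(x)\le\delta\ell_1^2\sup\chi .
\]
Fix $\lambda$ so large that $\delta C_A\le\gamma/2$, and then take $\ell_1$ small. The function $\rho_1=\rho-Q/x^2$ is then positive on $J$. This follows from the first bound near $x=0$ and from the second bound elsewhere. Also $\rho_1(0)=\gamma$ and $c_Q:=\delta\int_{\ell_0}^{\ell_1}\ell\,d\ell<1$.

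For a fixed $R>\max_J\rho_1$ and small $\epsilon>0$, write
\[
1+x^2\rho=(1-c_Q-\epsilon R)+(Q+c_Q)+(x^2+\epsilon)\rho_1+\epsilon(R-\rho_1).
\]
We represent each term and compute its contribution to the mean curvature at $x=0$, where the total mass is one.
\begin{itemize}
\item The first term is a positive constant and contributes $0$.
\item The second is a mixture of atoms of curvatures $-1/\ell^2$. It contributes $-\delta\lambda\ge-\gamma$.
\item In the third, $x^2+\epsilon=\int v^2g_\epsilon(x-v)\,dv$ has curvature $-1/\epsilon$, and $\rho_1$ has a fixed representation. The contribution is $\epsilon\gamma(-1/\epsilon+O(1))$.
\item The fourth is $\epsilon$ times a fixed representable function. It contributes $O(\epsilon)$.
\end{itemize}
The sum is at least $-3\gamma$ for small $\epsilon$.
\end{proof}

\begin{lemma}\label{lem:dict}
Fix $B$ and $\gamma\in(0,w_B)$. There are $r>0$ and measurable maps $x\mapsto\mu^{x,+},\mu^{x,-},\mu^{x,0}$ from $\R$ to a finite set of measures with the following properties. Put $J_x=[x-r,x+r]\cap[-B,B]$.
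\begin{enumerate}
\item[(i)] $\mu^{x,\pm}$ represents $(1+e^t)^{\pm1}$ on $J_x$, and $\bar s(t)\ge\pm\phi'(t)-\gamma$ on $J_x$.
\item[(ii)] $\mu^{x,0}$ represents $1+e^t$ on all of $[-B,B]$, and $\bar s(t)\ge w_B/2$ on $J_x$.
\end{enumerate}
The constants in \eqref{eq:rep} and \eqref{eq:cf} do not depend on $x$.
\end{lemma}

\begin{proof}
For each $a\in[-B,B]$ apply Lemma \ref{lem:curv}, with a short interval around $a$ for (i) and with $J=[-B,B]$ for (ii). By continuity, the required bound on $\bar s$ holds in a neighborhood of $a$. Take a finite subcover, and let $2r$ be smaller than its Lebesgue number.
\end{proof}

We call a vector $P$ \emph{accurate} if $\max_e|b_e^\top(P-\theta)|\le r$. A Gaussian observation with precision at least $cG$ is accurate except with probability $2Ne^{-c'/h}$.

\subsection{Replacement and Sufficiency}\label{sec:lem}

We use two matrix inequalities \cite[Theorems 1.1 and 6.2]{Tropp}. Suppose first that each observation is kept independently with probability $\pi$. The Gram matrix $G'$ of the kept observations satisfies
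\begin{equation}\label{eq:chernoff}
\PP\big((1-\epsilon)\pi G\preceq G'\preceq(1+\epsilon)\pi G\big)\ge1-2qe^{-\epsilon^2\pi/(3h)},\qquad0<\epsilon<1 .
\end{equation}
Next, if the $s_e$ are independent with $\E e^{|s_e|/K}\le K$, then for fixed $K$ and $\gamma>0$,
\begin{equation}\label{eq:bern}
\PP\big(-\gamma G\preceq G(s-\E s)\preceq\gamma G\big)\ge1-2Ne^{-c/h}.
\end{equation}
Indeed, after conjugation by $G^{-1/2}$, both the scale parameter and the variance parameter in the subexponential Bernstein inequality are $O(h)$.

\begin{lemma}\label{lem:swap}
Fix $K\ge1$. Let $(u_e,s_e)_{e\in[N]}$ and $(u'_e,s'_e)_{e\in[N]}$ be two sequences of independent pairs, each pair satisfying $\E|u|+\E e^{|s|/K}\le K$. Suppose that
\[
\E e^{\ii u_e\xi-s_e\xi^2/2}=\E e^{\ii u'_e\xi-s'_e\xi^2/2}\qquad\text{for }|\xi|\le1/K .
\]
Let $\Lambda$ satisfy $\Lambda+G(\min(\E s,\E s'))\succeq G/K$, with the minimum taken coordinatewise. Given the first sequence, draw
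\[
X\sim\cN\Big(\sum_eu_eb_e,\ \Lambda+G(s)\Big),
\]
and set $X=0$ if the covariance is not positive semidefinite. Define $X'$ in the same way from the second sequence. Then $\TV(X,X')\le CN^2e^{-c/h}$.
\end{lemma}

\begin{proof}
Consider first one pair from each sequence, and let $M\ge1$. Let $f_M(x)=\E[g_{M+s}(x-u);|s|\le M/2]$, and define $f'_M$ in the same way from $(u',s')$. For $|\xi|\le1/K$, their Fourier transforms differ by at most
\[
\E[e^{|s|\xi^2/2};|s|>M/2]+\E[e^{|s'|\xi^2/2};|s'|>M/2]\le2Ke^{-M/(4K)} .
\]
For other $\xi$, each transform is bounded by $e^{-M\xi^2/4}$. Fourier inversion gives $\|f_M-f'_M\|_\infty\le Ce^{-cM}$. Each function has mass at most $C\sqrt M/R$ outside $[-R,R]$. Taking $R=e^{cM/2}$ gives
\begin{equation}\label{eq:oned}
\|f_M-f'_M\|_1\le Ce^{-c'M}.
\end{equation}

Now replace the pairs one at a time. At step $e$, condition on all other pairs, and let $\Sigma$ be the covariance without the $e$th term. Since $b_eb_e^\top\preceq hG$, we have $\E\Sigma\succeq(1/K-Ch)G$. By \eqref{eq:bern}, $\Sigma\succeq G/(2K)$ except with probability $2Ne^{-c/h}$. On this event, $\Sigma\succeq Mb_eb_e^\top$ with $M=1/(2Kh)$.

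When $|s_e|\le M/2$, the vector is therefore the sum of $b_e\cdot\cN(u_e,M+s_e)$ and an independent vector whose law does not involve $(u_e,s_e)$. The same is true for $(u_e',s_e')$. By \eqref{eq:oned} and the exponential moments, the step changes the law by at most $CNe^{-c/h}$. Summing over $e$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:suff}
Suppose that the law of $\omega$ is proportional to $\exp\{\theta^\top a(\omega)+\theta^\top A(\omega)\theta/2\}\,\nu(d\omega)$. Here $\nu$, $a$ and $A\succ0$ do not depend on $\theta$, while the normalizing constant may. Given $\omega$, let $V\sim\cN(a+A\theta,A)$. Then the conditional law of $\omega$ given $V$ does not depend on $\theta$. Moreover, $A^{-1}(V-a)\sim\cN(\theta,A^{-1})$ given $\omega$.
\end{lemma}

\begin{proof}
Up to a factor depending only on $\theta$, the joint density at $(\omega,v)$ is $e^{\theta^\top v}$ times the $\cN(a,A)$ density at $v$, with respect to $\nu(d\omega)\,dv$. The last claim is immediate.
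\end{proof}

The hypothesis of Lemma \ref{lem:suff} is preserved if $\omega$ is conditioned on an event that does not depend on $\theta$. Such conditioning changes the law of $V$ by at most the probability of the complement.

\section{Proof of the Results for General Designs}\label{sec:pfmain}

\subsection{Proof of Theorem \ref{thm:down}}

Split the Gaussian observation into independent parts $P$ and $Y$, with precisions $\eta\Lambda/4$ and $\Lambda'=(1-\eta/4)\Lambda$. Then $\Lambda'\succeq(1+\eta/2)\cI(\theta)$. Apply Lemma \ref{lem:dict} with $\gamma=\eta w_B/4$. The vector $P$ is accurate except with probability $2Ne^{-c/h}$. Condition on an accurate $P$.

Consider the following auxiliary experiment. Draw $y$ from \eqref{eq:model}. Independently, draw each $(m_e,s_e)$ from $\mu^{x,-}_{t_e}$ with $x=b_e^\top P$. The factors $1+e^{t_e}$ cancel in the joint law of $\omega=(y,m,s)$. Hence this law has the form in Lemma \ref{lem:suff}, with
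\[
a=\sum_e(y_e+m_e)b_e,\qquad A=\Lambda'+G(s).
\]
We have $\Lambda'+G(\min(\E s,0))\succeq\Lambda'-\cI(\theta)-\gamma G\succeq\gamma G$. By \eqref{eq:bern}, $A\succ0$ except with probability $2Ne^{-c/h}$. Condition on $A\succ0$. This does not change the law of $y$, because $y$ is independent of $s$.

The sufficient statistic is
\[
V=\Lambda'\theta+\sum_e(y_e+u_e)b_e+\cN(0,A).
\]
Since $\E e^{\ii y_e\xi}=(1+e^{t_e+\ii\xi})/(1+e^{t_e})$, identity \eqref{eq:cf} gives $\E e^{\ii(y_e+u_e)\xi-s_e\xi^2/2}=1$ for small $\xi$. Apply Lemma \ref{lem:swap} to the pairs $(y_e+u_e,s_e)$ and $(0,0)$. It shows that $V$ is within $CN^2e^{-c/h}$ of $\cN(\Lambda'\theta,\Lambda')$, which is the law of $\Lambda'Y$.

We therefore draw $\omega$ from its conditional law given $V=\Lambda'Y$ and output $y$. This rule is the same for all $\theta$ for which $P$ is accurate. \qed

\subsection{One Round of the Reverse Construction}\label{sec:round}

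Put $S=\sum_ey_eb_e$, $c_1=w_B/4$ and $\kappa=c_1/32$. A round takes an input $Y$ that is independent of $S$ and forms
\begin{equation}\label{eq:round}
V=\kappa GY+W,\qquad W=S+\cN(0,3\kappa G/4).
\end{equation}
It then applies a Markov kernel to $V$. The next lemma shows that $W$ can be replaced by a noise for which the round is exact.

\begin{lemma}\label{lem:round}
There is a Markov kernel $\mathsf K$ such that, for each $\theta\in\Theta_B$, some random vector $W^\circ$ has the following properties.
\begin{enumerate}
\item[(a)] $\TV(W,W^\circ)\le CN^2e^{-c/h}$, with constants depending only on $B$.
\item[(b)] If $Y^\circ\sim\cN(\theta,(4\kappa G)^{-1})$ is independent of $W^\circ$, then $\mathsf K$ maps $\kappa GY^\circ+W^\circ$ exactly to $\cN(\theta,(c_1G)^{-1})$.
\item[(c)] For any $Y$ independent of $W^\circ$, the output of $\mathsf K$ on $\kappa GY+W^\circ$ has relative entropy at most $\KL(Y\,\|\,Y^\circ)/2$ with respect to $\cN(\theta,(c_1G)^{-1})$.
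\end{enumerate}
\end{lemma}

\begin{proof}
Use Lemma \ref{lem:dict}(ii), and consider the following auxiliary experiment. Draw $P\sim\cN(\theta,(\kappa G/2)^{-1})$. Given $P$, draw each $(m_e,s_e)$ from $\mu^{x,0}_{t_e}$ with $x=b_e^\top P$. These measures represent $1+e^t$ on all of $[-B,B]$, whether or not $P$ is accurate. Hence, for all $\theta\in\Theta_B$, the law of $\omega=(P,m,s)$ has the form in Lemma \ref{lem:suff}, with
\[
a=\frac\kappa2GP+\sum_em_eb_e,\qquad A=\frac\kappa2G+G(s).
\]
Condition on $A\succeq c_1G$. When $P$ is accurate, $\E[s_e\mid P]\ge2c_1$ for every $e$. By \eqref{eq:bern}, the conditioning event therefore fails with probability at most $4Ne^{-c/h}$.

Define $\mathsf K$ as follows. Draw $\omega$ given the sufficient statistic $V$, form $A^{-1}(V-a)$, and add independent noise with covariance $(c_1G)^{-1}-A^{-1}$. In the auxiliary experiment, the output is exactly $\cN(\theta,(c_1G)^{-1})$.

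In that experiment,
\[
V=\kappa G\theta+\frac\kappa2G(P-\theta)+\sum_eu_eb_e+\cN(0,A).
\]
Separate an independent $\cN(0,\kappa G/4)$ summand from the last term. Then $V$ has the law of $\kappa GY^\circ+W^\circ$, where $Y^\circ$ is independent of
\[
W^\circ=\frac\kappa2G(P-\theta)+\sum_eu_eb_e+\cN\Big(0,\frac\kappa4G+G(s)\Big).
\]
This proves (b).

The real noise $W$ has the law of $\frac\kappa2G(P-\theta)+\sum_ey_eb_e+\cN(0,\kappa G/4)$, with $P$ unconditioned and independent of $y$. Given an accurate $P$, Lemma \ref{lem:swap} applies to the pairs $(u_e,s_e)$ and $(y_e,0)$ with $\Lambda=\kappa G/4$, by \eqref{eq:cf}. Adding the probabilities of the exceptional events proves (a).

On the conditioning event, $\frac\kappa4G+G(s)\succeq c_1G/2$. Thus $W^\circ$ contains an independent $\cN(0,c_1G/2)$ summand. Its covariance is $64$ times that of $\kappa GY^\circ$. We now use the decay of entropy along the Ornstein--Uhlenbeck semigroup \cite[Chapter 5]{BGL}: if $\gamma_0$ is a normal law with covariance $\Sigma$, then for every law $\nu$,
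\[
\KL\big(\nu*\cN(0,\lambda\Sigma)\,\|\,\gamma_0*\cN(0,\lambda\Sigma)\big)\le\frac{\KL(\nu\,\|\,\gamma_0)}{1+\lambda}.
\]
Adding the rest of $W^\circ$ and applying $\mathsf K$ cannot increase relative entropy. Together with (b), this proves (c).
\end{proof}

\subsection{Proof of Theorem \ref{thm:up}}\label{sec:pfup}

We first show that a preliminary Gaussian observation is enough.

\begin{lemma}\label{lem:final}
Fix $B$, $\eta$ and $\kappa'>0$. Suppose that, independently of the comparisons, we have a Gaussian observation with precision $2\kappa'G$. Then the conclusion of Theorem \ref{thm:up} holds with error $CN^2e^{-c/h}$.
\end{lemma}

\begin{proof}
Split the observation into $P$ and $Y$, each with precision $\kappa'G$. Put $\widehat\Lambda=(1-\eta/2)\cI(P)$. Apply Lemma \ref{lem:dict} with $\gamma=\eta w_B/8$, and decrease $r$ so that $r\le\eta/8$. Condition on an accurate $P$. By \eqref{eq:stable},
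\[
(1-\eta)\cI(\theta)\preceq\widehat\Lambda\preceq(1-\eta/4)\cI(\theta).
\]

In an auxiliary experiment, draw each $(m_e,s_e)$ from $\mu^{x,+}_{t_e}$ with $x=b_e^\top P$. Lemma \ref{lem:suff} applies with $a=\sum_em_eb_e$ and $A=\kappa'G+G(s)$. Since $\E A\succeq\cI(\theta)-\gamma G\succeq\widehat\Lambda+\gamma G$, the event $A\succeq\widehat\Lambda$ fails with probability at most $2Ne^{-c/h}$. Condition on this event.

The sufficient statistic is $\kappa'G\theta+\sum_eu_eb_e+\cN(0,A)$. By Lemma \ref{lem:swap} with $\Lambda=\kappa'G$, it is within $CN^2e^{-c/h}$ of the observable vector
\[
V=\kappa'GY+S=\kappa'G\theta+\sum_ey_eb_e+\cN(0,\kappa'G).
\]
Draw $(m,s)$ given this $V$, and output $\widehat\theta=A^{-1}(V-a)+\cN(0,\widehat\Lambda^{-1}-A^{-1})$. Given $P$, its law is within the stated error of $\cN(\theta,\widehat\Lambda^{-1})$. In the conclusion, take $\Lambda=\widehat\Lambda$ if $P$ is accurate and $\Lambda=\cI(\theta)$ otherwise.
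\end{proof}

It remains to generate the preliminary observation from a small part of the data.

\emph{Step 1: batches.} Let $\tau=\eta w_B/2$, $T=\lceil h^{-1/2}\rceil$, and
\[
\pi_j=\frac\tau3\Big(\frac1T+2^{j-T}\Big),\qquad j\in[T].
\]
Then $\sum_j\pi_j\le\tau$, $\pi_{j+1}\le2\pi_j$ and $\pi_T\ge\tau/3$. Assign each observation independently to batch $j$ with probability $\pi_j$, and otherwise to batch $0$. By \eqref{eq:chernoff}, the Gram matrices of the batches satisfy
\begin{equation}\label{eq:batch}
\frac{\pi_j}2G\preceq G_j\preceq2\pi_jG\qquad\text{for all }j\in[T],
\end{equation}
except with probability $CN^2e^{-c/\sqrt h}$. Here we used $T\le N$, which follows from $h\ge1/N$. We may assume that this probability is below one, since otherwise the theorem is trivial. Fix a partition that satisfies \eqref{eq:batch}.

Each batch $j\ge1$ has leverage at most $2h/\pi_j\le C\sqrt h$. Also $G_{j+1}\preceq8G_j$, so that $4\kappa G_{j+1}\preceq c_1G_j$.

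\emph{Step 2: forgetting the starting point.} Start from pure noise, $Y_1\sim\cN(0,(4\kappa G_1)^{-1})$. In round $j$, apply \eqref{eq:round} and the kernel of Lemma \ref{lem:round} to $Y_j$ and batch $j$. For $j<T$, obtain $Y_{j+1}$ by adding to the output independent noise with covariance $(4\kappa G_{j+1})^{-1}-(c_1G_j)^{-1}$.

The noises $W_1,\dots,W_T$ are independent of each other and of $Y_1$. By Lemma \ref{lem:round}(a), replacing them by independent $W_j^\circ$ changes the law of the final output by at most $CN^3e^{-c/\sqrt h}$. After this replacement, each round at least halves the relative entropy to the corresponding normal law centered at $\theta$, by part (c). The initial relative entropy is
\[
2\kappa\,\theta^\top G_1\theta\le2\kappa NB^2 .
\]
By Pinsker's inequality, the final output is within $CN^3e^{-c/\sqrt h}+C\sqrt N\,2^{-T/2}$ of $\cN(\theta,(c_1G_T)^{-1})$. Its precision satisfies $c_1G_T\succeq(c_1\tau/6)G$.

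\emph{Step 3: the main batch.} Batch $0$ is independent of this output. Its Gram matrix is at least $(1-2\tau)G$, so its leverage is at most $2h$. Its Fisher information lies between $\cI(\theta)-(\tau/2)G\succeq(1-\eta/4)\cI(\theta)$ and $\cI(\theta)$. Apply Lemma \ref{lem:final} to batch $0$, with $\eta/2$ in place of $\eta$. \qed

\subsection{Proof of Proposition \ref{prop:nec}}\label{sec:pfnec}

Use the coordinates $t_i=\theta_i-\theta_n$. The target observation has independent coordinates $Y_i\sim\cN(t_i,1/(\kappa L))$. Take $L+2$ equally spaced points $x_j$ from $-B$ to $B$. There is a nonzero vector $\nu$ with $\sum_j\nu_j\phi(x_j)^l=0$ for $l=0,\dots,L$. Normalize it so that its positive and negative parts are probability measures. Drawing the $t_i$ independently from either part gives the same law for the comparisons.

By Parseval's identity, some $\xi$ with $|\xi|\le\pi(L+1)/(2B)$ satisfies
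\[
\Big|\sum_j\nu_je^{\ii\xi x_j}\Big|^2\ge\sum_j\nu_j^2\ge\frac4{L+2}.
\]
Hence the means of $e^{\ii\xi Y_i}$ under the two priors differ by at least $e^{-CL}$. If $L\le c\log n$ with $c$ small, Chebyshev's inequality shows that the two Gaussian mixtures are at total variation distance $1-o(1)$. The claim follows from the triangle inequality. \qed

\section{Proof of Theorem \ref{thm:er}}\label{sec:pfer}

By \eqref{eq:chernoff}, applied to the weighted complete graph, with probability tending to one we have
\[
\cI(\theta)=(1+o(1))\bar\cI(\theta),\qquad G\asymp npL\,\Id,\qquad h\lesssim1/(npL),\qquad N\lesssim n^2pL .
\]
The first two statements hold in the positive semidefinite order on $\mathbf 1^\perp$. To generate the comparisons, draw the graph and apply Theorem \ref{thm:down}. The error is $o(1)$ because $npL\gg\log n$.

For the other direction, Theorem \ref{thm:up} suffices when $npL\ge\log^3n$, after adjusting $\eta$ and adding a little noise. From now on, assume $npL<\log^3n$. We replace the start from pure noise by a direct construction. It produces, for each item, independent comparisons with a common virtual opponent, and then makes them Gaussian.

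\subsection{Repeated Trials}

\begin{lemma}\label{lem:bin}
Fix $B$. From $K$ independent Bernoulli$(\phi(t))$ variables with $|t|\le B$, one can generate $\cN(t,1/(cK))$ with error $Ce^{-cK}$.
\end{lemma}

\begin{proof}
Half of the trials give $x$ with $|x-t|\le r$, except with probability $Ce^{-cK}$. Let $\mu=\mu^{x,0}$. Let $S$ be the sum of the remaining $l\asymp K$ trials.

Let $(m,s)$ be the sum of $l$ independent draws from $\mu_t$, and let $\mathcal A=\{s\ge c_1l\}$. Each draw has mean curvature at least $2c_1$, so $\E e^{-\lambda(s-c_1l)}\le e^{-cl}$ for a small fixed $\lambda>0$. Consequently $\E[e^{-s\xi^2/2};\mathcal A^c]\le e^{-cl}$ for $\xi^2\le2\lambda$. Put
\[
f(j)=\E[g_s(j-m-st);\mathcal A].
\]
By \eqref{eq:cf}, the Fourier transform of $f$ on $\R$ is within $e^{-cl}$ of $\E e^{\ii\xi S}$ on a fixed neighborhood of $0$. It is bounded by $e^{-c_1l\xi^2/2}$ everywhere, and $|\E e^{\ii\xi S}|\le e^{-cl\xi^2}$ on $[-\pi,\pi]$. Fourier inversion gives $|f(j)-\PP(S=j)|\le Ce^{-cl}$ for all integers $j$.

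Poisson summation gives $\sum_{j\in\mathbb Z}g_s(j-v)=1+O(e^{-s})$ uniformly in $v$, for $s\ge1$. So $f$ has mass at most $1+Ce^{-cl}$ on $\mathbb Z$. Since $S$ takes only $l+1$ values, it follows that $\sum_j|f(j)-\PP(S=j)|\le Ce^{-c'l}$.

Consider the measure on $(m,s,j)\in\mathcal A\times\mathbb Z$ whose $j$-marginal is $f$. It equals
\[
(1+e^t)^{-l}e^{tj}\,g_s(j-m)\,\mu^{*l}(dm,ds).
\]
Hence the conditional law of $(m,s)$ given $j$ does not depend on $t$. Draw from it with $j=S$, and form $U=j-m+\sqrt sZ$ with an independent standard normal $Z$. Under the displayed measure, as in the smoothing argument of \cite{Reg}, the density of $U$ given $(m,s)$ is proportional to
\[
\sum_jg_s(j-m-st)\,g_s(v-j+m)=g_{2s}(v-st)\big(1+O(e^{-s})\big).
\]
Thus $U/s$ is within $Ce^{-cl}$ of $\cN(t,2/s)$ given $s$. Adding independent noise makes the variance $2/(c_1l)$.
\end{proof}

\subsection{A Preliminary Gaussian Observation}

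Fix a small $\tau>0$ and put $p_1=\tau p$. By randomization, write the comparison graph as the union of independent Erd\H{o}s--R\'enyi graphs $\cG_0,\cG_1,\cG_2$ with edge probabilities $p_0,p_1,p_1$. Here $1-p=(1-p_0)(1-p_1)^2$, so $p_0=(1-2\tau+o(1))p$. The outcomes on a pair are assigned to the first of these graphs that contains the pair. We use one outcome per pair on $\cG_1$ and $\cG_2$.

\begin{lemma}\label{lem:seed}
Fix $C_0$. From $\cG_0,\cG_1,\cG_2$ and the outcomes assigned to $\cG_1$ and $\cG_2$, one can generate a Gaussian observation with precision $(C_0\log n)\Id$ on $\mathbf 1^\perp$ that is independent of $\cG_0$ and its outcomes. The joint error is $o(1)$.
\end{lemma}

\begin{proof}
Condition on $\cG_0$. With probability tending to one, all degrees in the three graphs are at most $2np$.

\emph{Step 1: a token process.} Give tokens to $\lfloor n/2\rfloor$ items, and let $z_i\in\{0,1\}$ indicate that item $i$ holds one. Give each comparison assigned to $\cG_1$ an independent uniform time in $[0,np_1]$. At that time, if exactly one of the two items holds a token, the winner receives it. Let $\bar z_i$ be the time average of $z_i$ over $[np_1/2,np_1]$.

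Compare this with the chain in which every pair has fresh comparisons at Poisson rate $1/n$. In that chain a token moves from $i$ to an empty $j$ at rate $\phi(\theta_j-\theta_i)/n$. The two sets of comparisons can be coupled so that the expected number of unmatched ones is $O(n^2p^2)=O(\log^6n)$. A matched comparison does not increase the Hamming distance between the two configurations, and an unmatched one adds at most $2$. So the two vectors of time averages differ by $O_P(\log^6n)$ in $\ell_1$ norm.

The Poisson chain is reversible for the law proportional to $e^{\theta^\top z}$ on $\{\sum_iz_i=\lfloor n/2\rfloor\}$. The generating polynomial of this law is an elementary symmetric polynomial after rescaling the variables, so the law is strongly log-concave. By \cite{CGM}, the bases-exchange walk for an $l$-homogeneous strongly log-concave law has modified log-Sobolev constant at least $1/l$. That walk makes the same moves as our chain, with probabilities of order $1/n^2$. Comparing Dirichlet forms, our chain has modified log-Sobolev constant and spectral gap at least $c$. Its initial relative entropy is $O(n)$, so it is within $o(1)$ of stationarity at time $np_1/2$.

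Let $\varpi_i$ and $C_{ij}$ be the stationary means and covariances of the $z_i$. The $\varpi_i$ are bounded away from $0$ and $1$, because the weights $e^{\theta_i}$ are comparable. Newton's inequalities give $C_{ij}\le0$ for $i\ne j$. Since the total is fixed, $\sum_i|C_{ij}|=2C_{jj}\le1/2$. Together with the spectral gap, this shows that for the stationary chain,
\begin{equation}\label{eq:var}
\E\Big(\frac1n\sum_iv_i(\bar z_i-\varpi_i)\Big)^2\le\frac C{n\cdot np}\qquad\text{whenever }\|v\|_\infty\le1 .
\end{equation}
For $i\ne j$, exchanging $z_i$ and $z_j$ gives
\[
e^{\theta_j}\big(\varpi_i(1-\varpi_j)-C_{ij}\big)=e^{\theta_i}\big(\varpi_j(1-\varpi_i)-C_{ij}\big).
\]
Summing over $i$, we find a bounded constant $\theta_0$ such that, uniformly in $j$,
\begin{equation}\label{eq:odds}
\frac{\varpi_j}{1-\varpi_j}=e^{\theta_j-\theta_0}\big(1+O(1/n)\big).
\end{equation}

\emph{Step 2: a virtual opponent.} Let $K=\lceil C_1\log n\rceil$ and $p_2=C_2K/n$, where $C_1$ and $C_2$ are large constants. Since $p_2\le p_1$ for large $n$, we can thin $\cG_2$ to edge probability $p_2$. Let $\mathcal B_j$ consist of the items $j+1,\dots,j+\lfloor(n-1)/2\rfloor$ modulo $n$ that are not neighbors of $j$ in $\cG_0\cup\cG_1$. No pair is used by two items.

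Consider a remaining comparison of $j$ with $i\in\mathcal B_j$. Count a win of $j$ with probability $\bar z_i$, and a loss of $j$ with probability $1-\bar z_i$. Given Step 1, the resulting pairs of counts $(X_j,X_j')$ are independent across $j$. Their means are
\[
\lambda_j=p_2\sum_{i\in\mathcal B_j}\bar z_i\,\phi(\theta_j-\theta_i),\qquad
\lambda_j'=p_2\sum_{i\in\mathcal B_j}(1-\bar z_i)\,\phi(\theta_i-\theta_j).
\]
Suppose that we replace $\bar z_i$ by $\varpi_i$ and restore the excluded neighbors. By \eqref{eq:odds}, the ratio of the two sums becomes $e^{\theta_j-\theta_0}(1+O(1/n))$, and both sums are of order $np_2$. The exclusions and the coupling error change each sum by a relative amount $O_P(\log^6n/n)$. With \eqref{eq:var}, this gives
\begin{equation}\label{eq:eps}
\log\frac{\lambda_j}{\lambda_j'}=\theta_j-\theta_0+\epsilon_j,\qquad\sum_j\epsilon_j^2=O_P\Big(\frac1{np}\Big).
\end{equation}
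It also gives $\min_j\lambda_j\ge2K$ with probability tending to one, if $C_2$ is large.

\emph{Step 3: Poisson approximation.} Fix $j$. Let $a_i,a_i'\le p_2$ be the summands of $\lambda_j$ and $\lambda_j'$. Let $\zeta,\zeta'$ be independent circular complex normal variables with $\E|\zeta|^2=1/\lambda_j$ and $\E|\zeta'|^2=1/\lambda_j'$, and put $v_i=a_i\zeta+a_i'\zeta'$. Parseval's identity for Charlier polynomials (see \cite{ZH}), applied in each coordinate, gives
\[
\chi^2\big((X_j,X_j')\,\|\,\mathrm{Poi}(\lambda_j)\otimes\mathrm{Poi}(\lambda_j')\big)=\E\Big|\prod_i(1+v_i)e^{-v_i}-1\Big|^2 .
\]
For complex $v$ we have $|(1+v)e^{-v}|\le e^{|v|^2/2}$ and $|(1+v)e^{-v}-1|\le C|v|^2e^{|v|^2/2}$. So the right side is at most $C\E[H^2e^H]$, where
\[
H=\sum_i|v_i|^2\le2p_2\big(\lambda_j|\zeta|^2+\lambda_j'|\zeta'|^2\big).
\]
The divergence is therefore $O(p_2^2)$. Since $np_2^2\to0$, we may treat all the counts as independent Poisson variables.

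For each $j$, select $K$ of the counted outcomes at random. For large $C_1$, enough are available for all $j$ with probability tending to one. They are independent Bernoulli$(\phi(\theta_j-\theta_0+\epsilon_j))$ variables. Removing the $\epsilon_j$ costs relative entropy at most $K\sum_j\epsilon_j^2/8$, which is $o_P(1)$ by \eqref{eq:eps}.

Lemma \ref{lem:bin} now gives independent $\cN(\theta_j-\theta_0,1/(cK))$ variables, with total error $Cne^{-cK}$. Take $C_1$ large and center the vector, which removes $\theta_0$. The resulting law does not depend on $\cG_0$, and the outcomes on $\cG_0$ have not been used.
\end{proof}

\subsection{Completion of the Proof}

Apply the argument of \S\ref{sec:pfup} to the comparisons on $\cG_0$, with batch probabilities $\pi_j=\tau2^{j-T-1}$. Choose $T$ so that $\pi_1npL$ lies between $C_3\log n$ and $2C_3\log n$. Batch $j$ then has leverage at most $C/(2^jC_3\log n)$. For large $C_3$, the failure probabilities in \eqref{eq:batch} and the errors in Lemma \ref{lem:round}(a) sum to $o(1)$.

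Since $G_1\preceq C\log n\cdot\Id$, Lemma \ref{lem:seed} supplies the input $\cN(\theta,(4\kappa G_1)^{-1})$ for the first round. By Lemma \ref{lem:round}(b), each round passes a correct input to the next. The last round yields a Gaussian observation with precision at least $c\tau G$. Lemma \ref{lem:final} applied to the remaining comparisons completes the proof, because they carry a fraction $1-O(\tau)$ of $\bar\cI(\theta)$ and $\tau$ is arbitrary. \qed

\section{Proof of the Results in Section \ref{sec:app}}

\subsection{Proof of Theorem \ref{thm:beta}}\label{sec:pfbeta}

By Corollary \ref{cor:shift}, it suffices to consider $Y_i=\bar x_i^\top\gamma+\alpha_i+\sigma Z_i$ with $\sigma\asymp(npL)^{-1/2}$. Here $\gamma$ consists of an intercept and $\beta$. We measure all quantities in units of $\sigma$. Put
\[
\epsilon=k/n,\qquad\rho=\epsilon+n^{-1/2},\qquad\xi^2=\log(e+n\epsilon^2).
\]
In these units the claimed rate is $\rho/\xi$.

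\emph{Upper bound.} After splitting and changing $\sigma$ by a constant factor, we have two independent copies $Y$ and $Y'$. Let $\widetilde\gamma$ minimize $n^{-1}\sum_i\log\cosh(Y_i-\bar x_i^\top\gamma')$ over $\gamma'$. The gradient at $\gamma$ is $O_P(\rho)$. On the unit ball around $\gamma$, the Hessian is at least $c\,\Id$ with probability tending to one, as is seen by keeping only the terms with $\alpha_i=0$ and $|Z_i|\le1$. By convexity, $\Delta=\gamma-\widetilde\gamma=O_P(\rho)$. Define
\[
\widehat\gamma=\widetilde\gamma+\Big(\sum_i\bar x_i\bar x_i^\top\Big)^{-1}\sum_i\bar x_i\,\frac{e^{\xi^2/2}}{\xi}\sin\big(\xi(Y_i'-\bar x_i^\top\widetilde\gamma)\big).
\]
Given $Y$, the scalar factor in the $i$th term has mean $\xi^{-1}\sin(\xi(\alpha_i+\bar x_i^\top\Delta))$. This equals $\bar x_i^\top\Delta+O(\xi^2\|\Delta\|_2^3)$ when $\alpha_i=0$, and it is at most $1/\xi$ in absolute value in all cases. Hence
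\[
\widehat\gamma-\gamma=O_P\Big(\xi^2\rho^3+\epsilon\rho+\frac\epsilon\xi+\frac{e^{\xi^2/2}}{\xi\sqrt n}\Big)=O_P(\rho/\xi).
\]
The last step uses $\rho\lesssim1/\log n$ and $\xi\lesssim\sqrt{\log n}$. All bounds are uniform over $\Theta(k)$.

\emph{Lower bound.} If $k\le\sqrt n$, compare $\beta=0$ with $\beta=cn^{-1/2}e_1$, both with $\alpha=0$. If $k>\sqrt n$, we match moments as in \cite{CL}. Let $l=\lceil\xi^2\rceil+l_0$ with a large constant $l_0$, and put
\[
R=\sqrt l/3,\qquad\delta=\frac{\epsilon}{6K\sqrt l},\qquad a_i=\delta x_{i1}.
\]
By Bernstein's inequality, every polynomial $F$ of degree at most $l$ satisfies
\[
|F(a_i)-F(0)|\le\frac{2l|a_i|}R\max_{[-R,R]}|F|\le\epsilon\max_{[-R,R]}|F| .
\]
By the Hahn--Banach theorem, there is a signed measure $\nu_i$ on $[-R,R]$, with total variation norm $2w_i\le\epsilon$, such that $\int F\,d\nu_i=F(a_i)-F(0)$ for all these $F$. Write $\delta_x$ for a point mass. The probability measures
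\[
\frac{\delta_0+\nu_i^+}{1+w_i}\qquad\text{and}\qquad\frac{\delta_{a_i}+\nu_i^-}{1+w_i}
\]
have the same first $l$ moments. Draw the $\theta_i$ independently from the first measure when $\beta=0$, and from the second when $\beta=\delta e_1$. In both cases $\PP(\alpha_i\ne0)\le\epsilon/2$. Also $|\alpha_i|\le2R$, which is $o(1)$ in the original units. Both priors therefore lie in $\Theta(k)$ with probability tending to one.

The density of $Y_i$ under the first prior is at least $g_1/2$. Expanding in Hermite polynomials, the $\chi^2$ divergence between the two laws of $Y_i$ is at most
\[
2\sum_{j>l}\frac{(\epsilon R^j+|a_i|^j)^2}{j!}\le8\epsilon^2\sum_{j>l}(e/9)^j\le C\epsilon^2e^{-l}\le\frac{Ce^{-l_0}}n .
\]
For large $l_0$, the two joint laws are within $1/4$ in total variation. Since $\delta\asymp\rho/\xi$, Le Cam's two-hypothesis bound completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:gof}}\label{sec:pfgof}

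We use the following known result for $\cN(\mu,\Id)$ \cite{Ing,DJ,ACP}. If $\varrho>\varrho^*(a)$, one test separates $\mu=0$, with vanishing errors, from all $\mu$ having $k$ entries of absolute value at least $\sqrt{2\varrho\log n}$ and zeros elsewhere. If $\varrho<\varrho^*(a)$, the sum of the worst-case errors tends to one, even when the nonzero entries have absolute value exactly $\sqrt{2\varrho\log n}$.

Let $X$ be the covariate matrix. We can write $\bar\cI(X\beta)=D-W$, where $D=\mathrm{diag}(\cI_i(\beta))$ and $W_{ij}=pL\,\phi'((x_i-x_j)^\top\beta)$. The function $\phi'(t)=1/(4\cosh^2(t/2))$ is a mixture of centered Gaussian functions, so $W\succeq0$. Under $H_1$ we have $\|\alpha\|_\infty\to0$, and hence $\bar\cI(\theta)=(1+o(1))\bar\cI(X\beta)$.

\emph{Lower bound.} Fix $\beta$. Since $\bar\cI(\theta)\preceq(1+o(1))D$, Theorem \ref{thm:er} generates the comparisons from a Gaussian observation with precision $(1+\eta)D$. After subtracting $X\beta$ and standardizing, this is the Gaussian problem with $(1+\eta)\varrho$ in place of $\varrho$. Choose $\eta$ so that $(1+\eta)\varrho<\varrho^*(a)$.

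\emph{Upper bound.} By Theorem \ref{thm:er} and splitting, we obtain a Gaussian observation with precision $c\eta\,npL\,\Id$ on $\mathbf 1^\perp$, and an independent one with precision at least $(1-2\eta)\bar\cI(\theta)$. Since $k\le\sqrt n$, the estimator of \S\ref{sec:pfbeta} applied to the first observation satisfies $\|\widehat\beta-\beta\|_2=O_P((n^2pL)^{-1/2})$.

Condition on $\widehat\beta$, and write $(1-3\eta)\bar\cI(X\widehat\beta)=\widehat D-\widehat W$ as above. With probability tending to one, we can reduce the second observation to a vector $Y$ with this precision. Then
\[
\widehat D^{-1/2}\Big\{(\widehat D-\widehat W)(Y-X\widehat\beta)+\cN(0,\widehat W)\Big\}\sim\cN\big(\widehat D^{1/2}\alpha+v,\ \Id\big),
\]
where $v=\widehat D^{-1/2}\{(\widehat D-\widehat W)X(\beta-\widehat\beta)-\widehat W\alpha\}$. We have
\[
\|v\|_2\lesssim\sqrt{n^2pL}\,\|\widehat\beta-\beta\|_2+k\sqrt{\log n/n}=O_P(1).
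\]
The nonzero entries of $\widehat D^{1/2}\alpha$ have absolute value $(1+o_P(1))\sqrt{2(1-3\eta)\varrho\log n}$. Choose $\eta$ so that $(1-3\eta)\varrho>\varrho^*(a)$, and apply the Gaussian test. By the Cauchy--Schwarz inequality, the shift $v$ changes an error probability $\epsilon$ to at most $\sqrt\epsilon\,e^{\|v\|_2^2/2}$. Both errors therefore tend to zero. \qed

\end{document}
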